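\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\es}{\eta_*}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Quantised logarithmic delays in the Swift-Hohenberg and Ginzburg-Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the front that invades the unstable state in the Swift-Hohenberg, extended Fisher-Kolmogorov and complex Ginzburg-Landau equations, for an arbitrary bounded Lipschitz datum vanishing on a right half-line. Formal asymptotics predict a universal delay $\frac3{2\eta_*}\ln t$ behind the linear position. We prove that the delay of every nontrivial solution is $\frac{2n+1}{2\eta_*}\ln t+O(1)$ for some integer $n\ge1$, and that every $n$ occurs. For the Ginzburg-Landau equation with real coefficients, we obtain the corresponding law in every dimension and every direction, up to terms that vanish as $t\to+\infty$.
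\end{abstract}

\section{Introduction and main results}
\subsection{Model and question}
We consider the Cauchy problem for
\begin{equation}\label{eq}
u_t=P(\partial_x)u-b|u|^2u,\qquad t>0,\ x\in\R.
\end{equation}
Here $u$ is complex valued, $\Re b>0$, and $P$ is a polynomial of degree $2q\ge2$ with $\Re P(ik)\le C-ck^{2q}$ for $k\in\R$. The initial datum $u_0$ is \emph{steep}, by which we mean that it is bounded, Lipschitz, and zero on some half-line $[R,+\infty)$. The examples we have in mind are the Swift-Hohenberg, extended Fisher-Kolmogorov and complex Ginzburg-Landau equations:
\begin{align}
u_t&=-(1+\partial_x^2)^2u+\mu u-u^3,&&\mu>0,\label{sh}\\
u_t&=-\mu u_{xxxx}+u_{xx}+u-u^3,&&\mu>0,\ \mu\ne1/12,\label{efk}\\
u_t&=(1+i\alpha)u_{xx}+u-(1+i\alpha')|u|^2u,&&\alpha,\alpha'\in\R,\label{cgl}
\end{align}
with $u$ real in the first two. The state $0$ is unstable, and we follow its invasion through
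$$Z_\theta(t)=\sup\{x:\ |u(t,x)|\ge\theta\}.$$
The marginal stability theory of Dee and Langer \cite{DL}, refined by Ebert and van Saarloos \cite{EvS} and by Ebert, Spruijt and van Saarloos \cite{ESvS}, predicts
\begin{equation}\label{univ}
Z_\theta(t)=c_*t-\frac3{2\es}\ln t+O(1),
\end{equation}
where $c_*$ and $\es$ depend only on $P$. The law is called universal because it should not depend on the steep datum. The question in this paper is whether \eqref{univ} does hold for every nontrivial steep datum and, if not, what the possible behaviours are.

\subsection{Known results}
\subsubsection{Positive solutions of Fisher-KPP equations}
For the Fisher-KPP equation, \eqref{univ} is Bramson's theorem \cite{Br}. PDE proofs are given by Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR}, and by the last three of these authors \cite{NRR}. In $\R^N$, the number $3$ becomes $N+2$; see G\"artner \cite{Ga} and Roquejoffre, Rossi and Roussier-Michon \cite{RRR}.

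Our starting point is the work of Roquejoffre and Zhang \cite{RZ} on anisotropic nonlocal diffusion. As in \cite{HNRR,NRR}, the nonlinearity is seen from the leading edge as a Dirichlet condition. Their linearised operator is not symmetric and has no explicit Dirichlet kernel. They approximate this kernel by combining Fourier analysis with an odd reflection adapted to the operator, and they read the position of the front from the limit of the first moment. Positivity ensures that this limit is not zero.

\subsubsection{Equations without a maximum principle}
Collet and Eckmann \cite{CE} prove that steep solutions of \eqref{sh} cannot travel faster than $c_*$; such bounds are also obtained for \eqref{efk} and \eqref{cgl} in \cite{ESvS}. The work closest to ours is that of Avery and Scheel \cite{AS1}. They assume that a rigidly propagating front of speed $c_*$ exists and is marginally spectrally stable, and they prove \eqref{univ} for an open set of data. This applies to extended Fisher-KPP equations with a small fourth order term. Pushed pattern-forming fronts are treated by Avery, Carter and de Rijk \cite{ACR}. For the stability of the critical Ginzburg-Landau front, see \cite{AS2} and its references. The review \cite{AHS} records the selection problem as open for \eqref{sh}, and for \eqref{cgl} with $\alpha=\alpha'=0$ and complex data.

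None of these works bounds $Z_\theta$ from below for an arbitrary datum. The difficulty is that the limiting first moment may now vanish, and so may, a priori, all the following ones.

\subsection{Linear waves}
In a frame moving at speed $c_*$, the linearised equation has the solutions $e^{\lambda(\nu)t-\nu x}$, where
$$\lambda(\nu)=P(-\nu)-c_*\nu.$$
We assume that $c_*\in\R$ and $\es>0$ can be chosen so that the following holds.
\begin{itemize}
\item[(H1)] We have $\Re\lambda\le0$ on the line $\Re\nu=\es$, with equality exactly at $L\ge1$ points $\nu_l=\es+ik_l$. At these points $\lambda'(\nu_l)=0$, and $D_l:=\lambda''(\nu_l)/2$ has positive real part.
\item[(H2)] For every $\eta>\es$, each connected component of $\Omega_\eta=\{\es<\Re\nu<\eta,\ \Re\lambda(\nu)>0\}$ has one of the $\nu_l$ in its closure.
\end{itemize}
We write $\lambda(\nu_l)=i\omega_l$. In Section \ref{s-ex} we check both assumptions for \eqref{sh}--\eqref{cgl}, with $c_*$ the usual linear spreading speed.

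\subsection{Results}
Our main result is that the delay is always logarithmic, with a quantised coefficient.
\begin{theorem}\label{t1}
Assume {\rm(H1)--(H2)}. There is $\theta_0>0$, depending only on the equation, with the following property. For every steep $u_0\not\equiv0$ there is an integer $n\ge1$ such that, for all $\theta\in(0,\theta_0]$,
$$Z_\theta(t)=c_*t-\frac{2n+1}{2\es}\ln t+O(1)\qquad\text{as }t\to+\infty.$$
\end{theorem}
We call $n$ the \emph{order} of $u_0$, and we give the zero datum the order $+\infty$. The proof also describes the leading edge.
\begin{theorem}\label{t2}
In the setting of Theorem \ref{t1}, let $Y(t)=-\frac{2n+1}{2\es}\ln t$. There are $\kappa\in\C^L\setminus\{0\}$ and $C>0$ such that, for all $x\ge2$,
$$\limsup_{t\to+\infty}\Big|e^{\es x}u\big(t,c_*t+Y(t)+x\big)-x\sum_{l=1}^L\kappa_le^{i\omega_lt-ik_l(Y(t)+x)}\Big|\le C\ln x.$$
\end{theorem}
No value of $n$ can be left out. In particular, \eqref{univ} fails for some steep data.
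\begin{theorem}\label{t3}
Assume {\rm(H1)--(H2)} and let $n\ge1$.
\begin{itemize}
\item[(i)] There is a compactly supported steep datum of order exactly $n$. It can be taken real if $P$ and $b$ are real.
\item[(ii)] Every real normed space of steep data, of finite dimension larger than $2L(n-1)$, contains data of order at least $n$ with any prescribed norm.
\end{itemize}
\end{theorem}
In several dimensions the integer depends on the direction. Consider
\begin{equation}\label{gl}
u_t=\Delta u+u-|u|^2u,\qquad x\in\R^N,\quad u\in\R^d,
\end{equation}
which is the Allen-Cahn equation for $d=1$ and the Ginzburg-Landau equation for $d=2$. Let $U_*$ be the decreasing solution of $U_*''+2U_*'+U_*-U_*^3=0$ that joins $1$ to $0$ and satisfies $e^xU_*(x)=x+O(1)$ as $x\to+\infty$. For $p\in\R^d$, set $U_p(x)=\frac p{|p|}U_*(x-\ln|p|)$, with $U_0=0$.
\begin{theorem}\label{t4}
Let $N,d\ge1$, and let $u$ solve \eqref{gl} with a nontrivial, bounded, compactly supported datum. For every $e\in\mathbb S^{N-1}$ there are an integer $k=k(e)\ge0$ and a nonzero polynomial $\pi_e:e^\perp\to\R^d$ of degree at most $k$ such that
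$$u\Big(t,\Big(2t-\frac{N+2+k}2\ln t+x_1\Big)e+\sqrt t\,z'\Big)=U_{\pi_e(z')\exp(-|z'|^2/4)}(x_1)+o(1)$$
as $t\to+\infty$. For each $R>0$, this is uniform in $x_1\ge-R$ and $z'\in e^\perp$, $|z'|\le R$.
\end{theorem}
The polynomial $\pi_e$ inherits the symmetries of $u_0$ that fix $e$. Thus $k(e)\ge1$ if $u_0$ is odd across a hyperplane containing $e$. If $N=3$, $d=2$ and $u_0$ is equivariant of degree $j$ around the axis $\R e$, then $k(e)\ge|j|$.

Theorems \ref{t1}--\ref{t3} require no smallness, and no existence or stability of a travelling wave. They make no claim about the pattern left behind the front. At the excluded value $\mu=1/12$ in \eqref{efk}, the saddle point is degenerate, and we do not treat this case.

\subsection{Organisation of the paper}
We take from \cite{RZ} the idea of solving the Dirichlet problem of a nonsymmetric operator by an adapted odd reflection. Our reflection is $z\mapsto-z$, where $\lambda=i\omega_l+z^2$. It is an exact symmetry of the dispersion relation, so it gives access to moments of every order. A weighted energy inequality replaces the barriers.

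Section \ref{s2} collects the basic estimates. Section \ref{s3} shows that a limiting entire solution is located by the slope of its leading edge. Section \ref{s4} expresses this slope through the moments, with a computation deferred to the appendix. Section \ref{s5} proves that the delay is at most logarithmic, and Section \ref{s6} concludes the proofs of Theorems \ref{t1}--\ref{t3}. Section \ref{s7}, which can be read independently, proves Theorem \ref{t4}.

The letters $C,c$ denote positive constants, and $A\asymp B$ means $cB\le A\le CB$.

\section{Spreading speed, Laplace transform, dissipation}\label{s2}
\subsection{The three examples}\label{s-ex}
Set $\varrho=3\eta^2-\frac1{2\mu}$. For \eqref{sh}, \eqref{efk} and \eqref{cgl} respectively, $\Re P(-\eta-ik)$ equals
\begin{gather*}
\mu+4\eta^2+8\eta^4-(k^2-1-3\eta^2)^2,\\
1+\eta^2-\mu\eta^4+\mu\varrho^2-\mu(k^2-\varrho)^2,\\
1+(1+\alpha^2)\eta^2-(k+\alpha\eta)^2.
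\end{gather*}
Its maximum $\Lambda(\eta)$ over $k$ is $C^1$, strictly convex, superlinear, and positive at $0$. Let $c_*$ be the minimum of $\Lambda(\eta)/\eta$ over $\eta>0$, attained at $\es$. Then $\Re\lambda(\eta+ik)\le\Lambda(\eta)-c_*\eta$, and the right side vanishes at $\es$ together with its derivative. Hence $\lambda'(\nu_l)=0$.

The maxima in $k$ are nondegenerate, except for \eqref{efk} when $\varrho=0$ at $\es$. In that case $\es\Lambda'(\es)=\Lambda(\es)$ forces $\mu=1/12$. This gives (H1). For (H2), start from a point of $\Omega_\eta$ and move vertically, increasing $\Re\lambda$, up to a maximum in $k$. Then follow the curve of maxima to the left until $\nu_l$. On that curve $\Re\lambda=\Lambda(\Re\nu)-c_*\Re\nu>0$.

\subsection{Regularity estimates}
From now until the end of Section \ref{s6} we work in the moving frame, where
\begin{equation}\label{mov}
u_t=\lambda(-\partial_x)u-b|u|^2u.
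\end{equation}
We use the Laplace transforms
\begin{equation}\label{FG}
F(t,\nu)=\int_\R e^{\nu x}u\,dx,\qquad G(t,\nu)=b\int_\R e^{\nu x}|u|^2u\,dx,\qquad\text{so that}\quad F_t=\lambda F-G.
\end{equation}
When $e^{\eta x}u\in L^2$, Plancherel's formula gives
\begin{equation}\label{en}
\frac12\frac d{dt}\|e^{\eta x}u\|_2^2=\frac1{2\pi}\int_\R\Re\lambda(\eta+ik)\,|F(t,\eta+ik)|^2dk-\Re b\int_\R e^{2\eta x}|u|^4dx.
\end{equation}
\begin{lemma}\label{l-reg}
A bounded datum gives a global solution, real analytic in $x$ for $t>0$. It satisfies $|u|\le M$, where $M$ depends only on the equation and on $\|u_0\|_\infty$. For $t\ge1$ it satisfies $|u|\le M_0$, where $M_0$ depends only on the equation. With constants depending on $M$ and $\eta$,
\begin{align}
\|e^{\eta x}u(t)\|_\infty&\le Ce^{C(t-s)}\|e^{\eta x}u(s)\|_\infty\qquad(\eta>0,\ s\le t),\label{grow}\\
\|e^{\es x}u(t)\|_\infty&\le C\big(\|e^{\es x}u_0\|_\infty+\|e^{\es x}u_0\|_2\big).\label{upper}
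\end{align}
\end{lemma}
\begin{proof}
We use the classical bounds on the fundamental solution \cite{Ei}. Let $y(t)=\int|u|^2\cosh^{-2}(x-x_0)\,dx$. G\aa rding's inequality gives $y'\le Cy-cy^2$. So $u$ is bounded in the uniformly local space $L^2_{\rm ul}$, by a universal constant when $t\ge1/2$. Since $\|u^3\|_{L^1_{\rm ul}}\le\|u\|^2_{L^2_{\rm ul}}\|u\|_\infty$, Duhamel's formula yields, for $0<t-t_0\le1$,
$$\|u(t)\|_\infty\le C(t-t_0)^{-\frac1{4q}}+C\int_{t_0}^t(t-s)^{-\frac1{2q}}\|u(s)\|_\infty\,ds.$$
The singular Gronwall lemma and local existence give $M$ and $M_0$. Bounded solutions of semilinear parabolic systems with analytic nonlinearity are analytic for positive times \cite{Ta}; we apply this to the real and imaginary parts of $u$.

Now regard $b|u|^2$ as a bounded potential. Duhamel's formula gives \eqref{grow}, as well as smoothing from weighted $L^2$ to weighted $L^\infty$ in unit time. By \eqref{en} and (H1), $\|e^{\es x}u\|_2$ does not increase, whence \eqref{upper}. This is the upper bound of \cite{CE,ESvS}.
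\end{proof}

\subsection{The position $X$ and the coordinate $z$}
We measure the position of a solution by $X(t)$, where
$$m(t)=e^{\es X(t)}=\sup_{x\in\R}e^{\es x}|u(t,x)|^2.$$
For steep data, $m$ is continuous and bounded. Since $|u|\le\min(M,e^{-\es(x-X)/2})$, we have
\begin{equation}\label{Gb}
|G(t,\nu)|\le Ce^{\Re\nu\,X(t)}\qquad\text{for $\Re\nu$ in a compact subset of }(0,\tfrac32\es).
\end{equation}
Near $\nu_l$ there is a holomorphic change of variable
$$\nu(z)=\nu_l+z/\sqrt{D_l}+O(z^2),\qquad\lambda(\nu(z))=i\omega_l+z^2,\qquad|\arg\sqrt{D_l}|<\pi/4.$$
We often omit the index $l$. Fix $\vartheta>\pi/4$ with $\vartheta+|\arg\sqrt{D_l}|<\pi/2$ for all $l$. Then fix $r_0<1$ so small that, for $0<|z|\le2r_0$,
$$|\Re\nu(z)/\es-1|\le C_1|z|\le\tfrac14,\qquad\pm(\Re\nu(z)-\es)>0\ \text{ if }|\arg(\pm z)|\le\vartheta.$$
Let $\Sigma=\{0<|z|\le r_0,\ |\arg z|\ge\vartheta\}$. Its image contains all the points close to $\nu_l$ with $\Re\nu<\es$. Finally, set
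$$f(t,z)=e^{-i\omega_lt}F(t,\nu(z)),\qquad g(t,z)=e^{-i\omega_lt}G(t,\nu(z)),\qquad\text{so that}\quad f_t=z^2f-g.$$

\subsection{Two lemmas}
The first lemma says that the dissipation in \eqref{en} controls the position.
\begin{lemma}\label{l-diss}
Let $\ep\ge0$ be small and $\eta=\es-\ep$. Let $u$ solve \eqref{mov}, with $|u|\le M$ and $E(t)=\|e^{\eta x}u\|_2^2<\infty$. Then
$$E'+c\ep^2E+ce^{2\eta X}\le C\ep^3\sup_{\nu\in I_\ep}|F(t,\nu)|^2,\qquad I_\ep=\bigcup_l\{\eta+ik:\ |k-k_l|\le C\ep\},$$
with constants depending only on $M$ and the equation. In particular, for steep data,
\begin{equation}\label{m2}
\int_0^\infty m^2\,dt\le C\|e^{\es x}u_0\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi(\nu)=\prod_l(\nu-\nu_l)$. The polynomial $\Re\lambda(\es+ik)$ has $L$ double zeros, so $L\le q$. Near $\nu_l$ we have $\Re\lambda(\eta+ik)\le C\ep^2-c(k-k_l)^2$. Therefore, on $\Re\nu=\eta$,
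$$\Re\lambda\le-c|\Pi|^2+C\ep^2\mathbf 1_{I_\ep},\qquad|\Pi|\ge c\ep.$$
By \eqref{en}, it remains to show that $J:=\int e^{2\eta x}(|\Pi(-\partial_x)u|^2+|u|^4)\,dx\ge ce^{2\eta X}$.

We may assume $X=0$ and $J\le1$. Choose $x_0<0$ with $M^2e^{\es x_0}<1$. By interpolation, $\|u\|_{H^L(x_0-1,x_0)}\le CJ^{1/4}$. The solutions of $\Pi(-\partial_x)v=0$ are the combinations of the $e^{-\nu_lx}$. Variation of constants thus gives
$$|u(x)|\le CJ^{1/4}(1+x-x_0)^{1/2}e^{-\eta x}\qquad(x\ge x_0).$$
Hence $1=m\le CJ^{1/2}$.
\end{proof}
The second lemma is an elementary variant of Levinson's log-log theorem.
\begin{lemma}\label{l-lev}
Let $\Phi$ be holomorphic near the square $\{s=\sigma+i\xi:\ |\sigma|,|\xi|\le\rho\}$. Assume that $|\Phi|\le e^{1/\delta^2}$ there, and that $|\Phi|\le1/|\sigma|$ for $|\sigma|\ge\delta$. If $\delta$ is small enough in terms of $\rho$, then $|\Phi|\le C/\rho$ for $|s|\le\rho/2$, with $C$ absolute.
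\end{lemma}
\begin{proof}
For $|\sigma|\le\delta$, the maximum principle gives
$$\ln(\delta|\Phi|)\le2\delta^{-2}\cos(\sigma/\delta)\cosh(\xi/\delta)/\cosh(\rho/\delta).$$
So $|\Phi|\le e/|\sigma|$ on the circle $|s|=\rho':=3\rho/4$ if $\delta$ is small. On that circle $|s^2+\rho'^2|=2\rho'|\sigma|$. Apply the maximum principle to $(s^2+\rho'^2)\Phi$.
\end{proof}

\section{Entire solutions and their slopes}\label{s3}
We call \emph{front} a bounded solution $U$ of \eqref{mov} on $\R\times\R$ such that $e^{\eta x}U$ is bounded for every $\eta\in(0,\es)$. We set $\bar X=\sup_tX(t)$. For $0<\Re\nu<\es$, the transform $F$ of a front is bounded in time. So \eqref{FG} gives
\begin{equation}\label{fb}
F(t,\nu)=\begin{cases}-\int_0^\infty e^{\lambda s}G(t-s,\nu)\,ds&\text{if }\Re\lambda<0,\\[1mm]
\phantom{-}\int_0^\infty e^{-\lambda s}G(t+s,\nu)\,ds&\text{if }\Re\lambda>0.\end{cases}
\end{equation}
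The first formula extends $f(t,\cdot)$ holomorphically to $\{0<|z|<2r_0,\ |\arg z|>\pi/4\}$, and the extension still solves $f_t=z^2f-g$. Let $C_r$ be the half-circle from $ir$ to $-ir$ through $-r$.
\begin{proposition}\label{p-front}
For every front, the limits
$$p_l=\lim_{r\to0}\frac1{\pi i}\int_{C_r}f(0,z)\,z\,dz$$
exist. We call $p=(p_l)$ its slope. If $U\not\equiv0$, then $|p|\asymp e^{\es\bar X}$, and
\begin{equation}\label{tail}
\Big|U(t,x)-(x-\bar X)\sum_l\frac{p_l}{D_l}e^{i\omega_lt-\nu_lx}\Big|\le C|p|e^{-\es x}\ln(x-\bar X)\qquad\text{for }x\ge\bar X+C.
\end{equation}
The constants depend only on the equation.
\end{proposition}
\begin{proof}
We have $|U|\le M_0$. Replacing $U$ by $U(t,x+x_0)$ multiplies $f$ by $e^{-\nu(z)x_0}$. In view of \eqref{f2} below, it multiplies $p_l$ by $e^{-\nu_lx_0}$. So we may assume $\bar X=0$. For $0<y\le1$, let
$$\bar m(y)^2=\sup_t\,y^2\int_t^{t+y^{-2}}m^2.$$
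By \eqref{grow} and $\sup m=1$, we have $cy\le\bar m(y)\le1$. Also $\bar m(y)\le2\bar m(y')\max(1,y/y')$.

\medskip\noindent{\bf Step 1. Two bounds.} By \eqref{Gb}, $|g|\le Cm^{3/4}$ for $|z|\le2r_0$. So \eqref{fb} gives $|f|\le C/|\Re z^2|$. Across the rays $\arg z=\pm3\pi/4$ we use Lemma \ref{l-lev} in the variable $z^2$, with $\delta$ arbitrarily small. This gives
\begin{equation}\label{f2}
|f(t,z)|\le C|z|^{-2}\qquad\text{on }\Sigma.
\end{equation}
If $\vartheta\le|\arg z|\le\pi-\vartheta$, the first formula in \eqref{fb} applies at both $z$ and $-z$. By H\"older's inequality,
\begin{equation}\label{odd}
|f(t,z)-f(t,-z)|\le C|z|\int_0^\infty e^{-c|z|^2s}m(t-s)^{3/4}ds\le\frac{C\,\bar m(|z|)^{3/4}}{|z|}.
\end{equation}

\noindent{\bf Step 2. Recovering $f$ from its odd part.} Let $z\in\Sigma$ with $|z|\le r_0/2$. Choose $\phi\in\{\pi/2,\pi-\vartheta\}$ so that $z$ makes an angle at least $c$ with the line $e^{i\phi}\R$. For small $r$, one of $\pm z$ lies in the half-annulus
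$$\mathcal A=\{r<|w|<r_0,\ \phi<\arg w<\phi+\pi\}\subset\Sigma.$$
If it is $-z$, then \eqref{odd} applies at $z$. The value of $f$ at the point that lies in $\mathcal A$ is
$$\frac1{\pi i}\int_{\partial\mathcal A}\frac{f(t,w)\,w}{w^2-z^2}\,dw.$$
The outer arc contributes $O(1)$. The two radial sides combine into an integral of $f(t,w)-f(t,-w)$. It converges as $r\to0$ and is bounded by
$$C\int_0^{r_0}\frac{\bar m(y)^{3/4}}{y^2+|z|^2}\,dy\le\frac{C\,\bar m(|z|)^{3/4}}{|z|}.$$
The inner arc contributes $z^{-2}\frac1{\pi i}\int f(t,w)w\,dw+o(1)$ as $r\to0$, the arc being run counterclockwise. So this last integral has a limit. The limit does not depend on $\phi$, by \eqref{odd}. It does not depend on $t$, because $f_t=O(1)$ on $\Sigma$ by \eqref{f2}. Thus $p_l$ exists, $|p|\le C$, and
\begin{equation}\label{pole}
|f(t,z)-p_lz^{-2}|\le C\,\bar m(|z|)^{3/4}/|z|\qquad(z\in\Sigma,\ |z|\le r_0/2).
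\end{equation}

\noindent{\bf Step 3. The slope is not small.} Apply Lemma \ref{l-diss} with $\ep>0$, and let $S=\sup_t\sup_{I_\ep}|F|^2$. As $E$ is bounded on $\R$, we get $E\le C\ep S$. Now integrate over a time $\ep^{-2}$, using $e^{2\eta X}\ge m^2$. With \eqref{pole} and $\bar m(\ep)\ge c\ep$, this gives
$$\bar m(\ep)^2\le C\ep^3S\le C|p|^2/\ep+C\ep\,\bar m(\ep)^{3/2}\le C|p|^2/\ep+C\ep^{1/2}\bar m(\ep)^2.$$
Fixing $\ep$ small, we obtain $|p|\ge c$.

\medskip\noindent{\bf Step 4. The tail.} The Laplace transform of $x_+e^{-\nu_lx}$ is $(\nu-\nu_l)^{-2}$. On the line $\Re\nu=\es-1/x$, consider $F-\sum_lp_le^{i\omega_lt}D_l^{-1}(\nu-\nu_l)^{-2}$. By \eqref{pole} it is $O(|\nu-\nu_l|^{-1})$ near $\nu_l$, and by \eqref{fb} it is $O(|\nu|^{-2})$ elsewhere. Fourier inversion gives \eqref{tail}.
\end{proof}

\section{The Dirichlet approximation ahead of the front}\label{s4}
\subsection{Frames}
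For a steep datum and an integer $i\ge0$, set
$$\|u_0\|_{(i)}=\|(1+e^{\es x})u_0\|_\infty+\|e^{\es x}u_0\|_2+\max_l\max_{i'\le i}\sup_\Sigma|\partial_z^{i'}f(0,z)|.$$
A \emph{frame} is a sequence $(u^j,t_j,Y_j)$, where the $u^j$ are solutions with $\|u_0^j\|_{(0)}$ bounded, $t_j\to+\infty$, $Y_j=O(\sqrt{t_j})$, and
$$\es(X^j(s)-Y_j)\le(t_j-s)_+/\sqrt{t_j}\qquad\text{for all }s\ge0.$$
\begin{proposition}\label{p-frame}
Along a subsequence of any frame, $u^j(t_j+t,Y_j+x)$ converges locally uniformly to a front $U$. The value of $m(0)$ for $U$ is $\lim_jm^j(t_j)e^{-\es Y_j}$. The slope of $U$ is $p_l=\lim_{r\to0}\lim_jS_r$, where
$$S_r=\frac1{\pi i}\int_{-r}^rF^j(t_j,\nu(iy))\,e^{-\nu(iy)Y_j}\,y\,dy.$$
\end{proposition}
\begin{proof}
Parabolic estimates give a bounded limit $U$. Let $F_j,G_j$ be the transforms of the shifted solutions, defined for $t\ge-t_j$. For $|\Re\nu/\es-1|\le1/4$, \eqref{Gb} gives $|G_j(s,\nu)|\le Ce^{2s_-/\sqrt{t_j}}$, where $s_-=\max(-s,0)$.

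Let $\Re\nu$ stay in a compact subset of $[\frac34\es,\es)$. By \eqref{upper}, $|F_j|\le Ce^{C\sqrt{t_j}}$ at all times. Let $\delta_j=A/\sqrt{t_j}$ with $A$ large. We integrate \eqref{FG} from $-t_j$ when $\Re\lambda\le-\delta_j$, and from $+\infty$ when $\Re\lambda\ge\delta_j$. In both cases $|F_j(t,\nu)|\le C/|\Re\lambda|$ for $j\ge j_0(t)$, with $C$ independent of $t$.

Fix $\eta<\es$ close to $\es$. At the points of the line $\Re\nu=\eta$ where $\Re\lambda=0$ we have $\lambda'\ne0$. Near them we apply Lemma \ref{l-lev} in the variable $\lambda$. Hence $|F_j(t,\eta+ik)|\le C_\eta/(1+k^2)$, and
$$e^{\eta x}|u^j(t_j+t,Y_j+x)|\le C_\eta\qquad(j\ge j_0(t)).$$
So $U$ is a front, and the statement on $m(0)$ follows.

Finally, $F_j(0,\nu(z))$ converges to the transform of $U$ uniformly on $C_r$. This follows by dominated convergence: in the definition of $F_j$ where $\Re\nu<\es$, and in Duhamel's formula from $-t_j$ where $\Re z^2<0$. In the latter, the initial term tends to $0$ because $f^j(0,\cdot)$ is bounded on $\Sigma$. For each $j$, Cauchy's theorem allows us to replace $C_r$ by its diameter, which gives $S_r$.
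\end{proof}
Note that $S_r$ involves only the odd part in $z$ of $Fe^{-\nu Y_j}$. For the heat equation, it is the low frequency part of the derivative at $Y_j$ of the odd reflection about that point.

\subsection{Moments}
Let $u_0$ be steep. For $\Re z^2>0$, set
\begin{equation}\label{a}
a(z)=f(0,z)-\int_0^\infty e^{-z^2s}g(s,z)\,ds=\lim_{t\to+\infty}e^{-z^2t}f(t,z).
\end{equation}
In the left sector $|\arg(-z)|<\pi/4$ we have $\Re\nu<\es$, so $f$ is bounded in time and
\begin{equation}\label{left}
a(z)=0\qquad\text{for }|\arg(-z)|<\pi/4.
\end{equation}
For the Fisher-KPP equation, this is the relation of Berestycki, Brunet and Derrida \cite{BBD}. Writing $[z^i]$ for a Taylor coefficient at $0$, we define the \emph{moments} $a_i=(a_{l,i})_l\in\C^L$ by
$$a_{l,i}=[z^i]f(0,z)-\int_0^\infty[z^i]\big(e^{-z^2s}g(s,z)\big)\,ds.$$
\begin{lemma}\label{l-mom}
Let $n\ge1$, and assume $m(s)=O(s^{-\beta})$ for some $\beta>n$. Then $a_0,\dots,a_{2n-1}$ are well defined, and $a_0=\dots=a_{2n-2}=0$.
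\end{lemma}
\begin{proof}
For each $\ep>0$, \eqref{Gb} gives $|g|\le Cm^{1-\ep}$ on a small disc. Hence
\begin{equation}\label{coef}
\big|[z^i](e^{-z^2s}g)\big|\le C_\ep(1+s)^{\lfloor i/2\rfloor}m(s)^{1-\ep},
\end{equation}
which gives the first claim. For small real $z$ we also have $|\partial_z^i(e^{-z^2s}g)|\le C_\ep(1+s)^{i/2}m^{1-\ep}$. So \eqref{a} defines a $C^{2n-2}$ function on a real neighbourhood of $0$. It vanishes for $z<0$, by \eqref{left}.
\end{proof}

\subsection{The slope in terms of the moments}
After a translation in $x$, we assume from now on that $m\le1/2$. A single translation serves for a family with $\|u_0\|_{(0)}$ bounded.

Consider a sequence $(u,n,t,Y)$, whose index $j$ we omit, with $n\ge0$ an integer, $t\to+\infty$ and $Y\le0$. We assume that either $u\not\equiv0$ is fixed, or $n$ is fixed and $\|u_0\|_{(2n+1)}$ is bounded. When $n\ge1$, we assume that each $u$ satisfies the hypothesis of Lemma \ref{l-mom}. We consider two kinds of envelope for $m$.
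\begin{itemize}
\item[(P)] \emph{Powers.} We have $n+1\le t^{1/20}$. There are exponents $0\le\beta_-\le\beta_+\le n+\frac{11}{10}$, with $\beta_-\ge n+c$ if $n\ge1$, such that $t^{\beta_+}e^{\es Y}\ge(n+1)^{10n}$ and
$$m(s)\le e^{\es Y}(t/s)^{\beta_+}\quad(1\le s\le t),\qquad m(s)\le e^{\es Y}(t/s)^{\beta_-}\quad(s\ge t).$$
\item[(S)] \emph{Stretched exponentials.} We have $n=\lfloor\beta\rfloor$, where $\beta\to+\infty$ and $\beta=o(\sqrt t)$. With $\gamma=1/25$,
$$m(s)\le e^{\es Y}\exp\Big(\frac\beta\gamma\big(1-(s/t)^\gamma\big)\Big)\qquad(s\ge0).$$
\end{itemize}
\begin{proposition}\label{p-slope}
Under {\rm(P)} or {\rm(S)}, the sequence $(u,t,Y)$ is eventually a frame.
\begin{itemize}
\item[(i)] If $n=0$, or if $a_{2n-1}=0$ along the sequence, then $m(t)e^{-\es Y}\to0$.
\item[(ii)] If $n\ge1$ is fixed, then along any subsequence given by Proposition \ref{p-frame},
$$p_l=\lim\frac{(-1)^{n-1}\Gamma(n+\frac12)}\pi\,a_{l,2n-1}\,t^{-n-\frac12}\,e^{i\omega_lt-\nu_lY}.$$
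\end{itemize}
\end{proposition}
The proof is given in Appendix \ref{app}.

\section{The delay is at most logarithmic}\label{s5}
\subsection{Overview of the argument}
We fix a steep $u_0\not\equiv0$, translated so that it also vanishes on $[0,+\infty)$. Suppose that $m$ decays faster than every power. Then all the moments vanish. By Proposition \ref{p-slope}, the graph of $m$ cannot touch an envelope of type (P) or (S) at large times. This forces a decay like $e^{-c\sqrt t}$, and at that rate a uniqueness theorem from complex analysis applies. We begin with this last step.

\subsection{A lower bound of order $\sqrt t$}
\begin{proposition}\label{p-sqrt}
There is no $c>0$ such that $m(t)=O(e^{-c\sqrt t})$.
\end{proposition}
\begin{proof}
Otherwise $|g(s,z)|\le Ce^{-2c_0\sqrt s}$ for $|z|\le r_0$ and some $c_0>0$.

\medskip\noindent{\bf Step 1. The function $a$ vanishes in the right sector.} Let $a^T(z)=f(0,z)-\int_0^Te^{-z^2s}g\,ds$ and $R^2=c_0/\sqrt T$, with $T$ large. Then $|a^T|\le C$ for $|z|\le R$, and $|a-a^T|\le Ce^{-c_0\sqrt T}$ for $\Re z^2>0$. By \eqref{left}, $|a^T|\le Ce^{-c_0\sqrt T}$ on the disc $|z+R/4|\le R/8$. The three circles theorem gives $|a^T|\le Ce^{-c\sqrt T}$ for $|z|\le R/4$.

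Choosing $T$ so that $R=4|z|$, we get $|a(z)|\le Ce^{-c/|z|^2}$ for small $z$ with $|\arg z|<\pi/4$. Thus $a(\zeta^{-1/2})$ is holomorphic and $O(e^{-c|\zeta|})$ in a right half-plane. Such a function is zero, because its logarithmic integral on the boundary diverges.

\medskip\noindent{\bf Step 2. The solution vanishes far ahead.} Let $\eta_j=2^{j-1}\es$ and $\gamma_j=(2^j-1)\ep$. We show by induction on $j\ge0$ that, for every $\ep>0$,
\begin{equation}\label{ind}
e^{\eta_jx}|u(t,x)|\le K_je^{\gamma_jt},\qquad\text{with }K_{j+1}\le C_\ep(2^j+K_j^2).
\end{equation}
For $j=0$ this is the boundedness of $m$. Assume the bound at rank $j$. Together with $|u|\le M$, it gives, for $0<\Re\nu<3\eta_j$,
$$|G(t,\nu)|\le|b|\Big(\frac{M^3}{\Re\nu}+\frac1{3\eta_j-\Re\nu}\Big)\big(K_je^{\gamma_jt}\big)^{\Re\nu/\eta_j}.$$
Since $\ep$ is arbitrary, $F(0,\nu)-\int_0^\infty e^{-\lambda s}G\,ds$ is holomorphic in $\Omega_{3\eta_j}$. By Step 1 and (H2), it vanishes there. So $F(t,\nu)=\int_t^\infty e^{\lambda(t-s)}G(s,\nu)\,ds$ in $\Omega_{3\eta_j}$.

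On the line $\nu=\eta_{j+1}+ik$, set $w(k)=\Re\lambda-2\gamma_j-\ep/2$. We use the last formula where $w>0$, which does not happen if $j=0$, and Duhamel's formula from time $0$ where $w\le0$. This gives
$$e^{-\gamma_{j+1}t}|F(t,\nu)|\le|F(0,\nu)|+\frac{CK_j^2}{|w(k)|+\ep/2}.$$
The first term has integral at most $C\|e^{\eta_{j+1}x}u_0\|_{H^1}\le C2^j$. The polynomial $w$ has degree $2q$ and a leading coefficient independent of $j$. So $\{|w|\le h\}$ has measure at most $Ch^{1/(2q)}$, and the second term has integral at most $C_\ep K_j^2$. Fourier inversion proves \eqref{ind}.

For $\ep=1$ we obtain $K_j\le C^{2^j}$, hence $|u|\le(Ce^{t-\es x/2})^{2^j}$ for all $j$. So $u(t,\cdot)$ vanishes on a half-line. By analyticity $u(t,\cdot)\equiv0$ for every $t>0$, contradicting $u_0\not\equiv0$.
\end{proof}

\subsection{From $\sqrt t$ to $\ln t$}
\begin{proposition}\label{p-fin}
The number $\beta_*=\sup\{\beta\ge0:\ m(t)=O(t^{-\beta})\}$ is finite.
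\end{proposition}
\begin{proof}
Assume the contrary. By Lemma \ref{l-mom}, all the moments vanish.

Let $M_n=\max_{s\ge1}s^{n+1/2}m(s)$, attained at $t$, and let $Y=X(t)$. Suppose that $M_n\ge(n+1)^{20n+10}$ for infinitely many $n$. For these $n$ we have $t\ge(n+1)^{20}$, since $m\le1$. So (P) holds with $\beta_\pm=n+\frac12$, and Proposition \ref{p-slope}(i) contradicts $m(t)=e^{\es Y}$. Hence $m(s)\le((n+1)^{20}/s)^{n+1/2}$ for all large $n$. The choice $n+1=\lfloor(s/e)^{1/20}\rfloor$ gives $m(s)\le C\exp(-cs^{1/20})$.

Consequently, for $B>0$ and $\gamma=1/25$, the function $m(s)e^{Bs^\gamma}$ has a maximum on $[0,+\infty)$, at some $t_B$. Suppose that $t_B^{1/2-\gamma}\le KB$ for some $K$ and all large $B$. Given a large $s$, choose $B=(s/2)^{1/2-\gamma}/K$. Then $t_B\le s/2$, and
$$m(s)\le\exp\big(B(s/2)^\gamma-Bs^\gamma\big)=e^{-c\sqrt s}.$$
This is excluded by Proposition \ref{p-sqrt}. So $B=o(t_B^{1/2-\gamma})$ along some sequence $B\to+\infty$. Then (S) holds with $t=t_B$, $Y=X(t)$ and $\beta=\gamma Bt^\gamma$. Proposition \ref{p-slope}(i) again gives a contradiction.
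\end{proof}

\section{The final argument in one dimension}\label{s6}
\subsection{Proof of Theorems \ref{t1} and \ref{t2}}
We select times in the manner of P\'olya peaks. Let $0\le\beta_-\le\beta_+$ be such that $s^{\beta_-}m(s)$ is bounded and $s^{\beta_+}m(s)$ is not. Set $w_T(s)=\min(s^{\beta_+},T^{\beta_+-\beta_-}s^{\beta_-})$. Then $\sup_{s\ge1}w_Tm$ is finite, and it tends to $+\infty$ with $T$. Choose $t\ge1$ where $w_Tm$ exceeds half of this supremum, and define $Y$ by $e^{\es Y}=2m(t)$. The two bounds on $m$ in (P) hold, and $t^{\beta_+}m(t)\to+\infty$ as $T\to+\infty$.

Let $n$ be the integer with $n<\beta_*\le n+1$, or $n=0$ if $\beta_*=0$. Take $\beta_\pm$ close to $\beta_*$, so that (P) holds. Since $m(t)e^{-\es Y}=\frac12$, Proposition \ref{p-slope}(i) shows that $n\ge1$ and $a_{2n-1}\ne0$. Along a subsequence we have a nonzero limiting front, whose slope is not zero by Proposition \ref{p-front}. So Proposition \ref{p-slope}(ii) gives $m(t)\asymp t^{-n-1/2}$ along that subsequence. Therefore
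$$\beta_-\le n+\tfrac12<\beta_+.$$
It follows that $\beta_*=n+\frac12$. It also follows that $\beta_+=\beta_*$ is not an admissible choice. In other words, $m(s)\le Ks^{-n-1/2}$ for some $K$, and we take $K\ge(n+1)^{10n}$.

Now let $t_j\to+\infty$ be arbitrary, and let $Y(t)$ be as in Theorem \ref{t2}. Condition (P) holds at $(t_j,Y(t_j)+\es^{-1}\ln K)$, with $\beta_\pm=n+\frac12$. So, along a subsequence, $u(t_j+t,Y(t_j)+x)$ converges to a front $U$ of slope
$$p_l=\lim_jD_l\kappa_le^{i\omega_lt_j-ik_lY(t_j)},\qquad\kappa_l=\frac{(-1)^{n-1}\Gamma(n+\frac12)}{\pi D_l}\,a_{l,2n-1}.$$
The number $|p|>0$ does not depend on the sequence, so $\bar X$ is bounded independently of it. Estimate \eqref{tail} then gives Theorem \ref{t2}.

The functions $e^{-ik_lx}$ are linearly independent on every unit interval. So \eqref{tail} also provides $x_0$ and $\theta_0>0$, depending only on the equation, such that $|U(0,\cdot)|>\theta_0$ somewhere in $\bar X+[x_0,x_0+1]$. This gives the lower bound in Theorem \ref{t1}. The upper bound follows from $|u|\le e^{-\es(x-X)/2}$ and $X(t)\le Y(t)+C$.\qed

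\subsection{Proof of Theorem \ref{t3}}
By the preceding proof and Lemma \ref{l-mom}, a datum of order at least $n$ has order exactly $n$ if and only if $a_{2n-1}\ne0$. We need a uniform bound on such data.
\begin{lemma}\label{l-unif}
If $u_0$ has order at least $n$ and $\|u_0\|_{(2n-1)}\le K$, then $m(s)\le C_{K,n}(1+s)^{-n-1/10}$.
\end{lemma}
\begin{proof}
Otherwise $\max_{s\ge1}s^{n+1/10}m(s)\to+\infty$ along a sequence of such data. Let $t$ be a maximum point and $Y=X(t)$. Then (P) holds with $n-1$ in place of $n$, and $\beta_\pm=n+\frac1{10}$. Either $n-1=0$ or $a_{2n-3}=0$. This contradicts Proposition \ref{p-slope}(i).
\end{proof}
\noindent{\bf Proof of (ii).} Let $\mathcal S$ be a sphere centred at $0$ in the given space. Solutions depend continuously on $u_0\in\mathcal S$, in all the weighted sup norms, on bounded time intervals. By Lemma \ref{l-unif} and \eqref{coef}, the data of order at least $i$ form a closed symmetric subset of $\mathcal S$, on which $a_{2i-1}$ is continuous and odd. Extend $a_{2i-1}$ to an odd continuous map $\mathcal S\to\C^L$. By the Borsuk-Ulam theorem, the extensions for $1\le i<n$ have a common zero. By induction on $i$, this zero has order at least $n$.

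\medskip\noindent{\bf Proof of (i).} Choose functions $\psi_1,\dots,\psi_n$, each a real odd polynomial times $e^{-x^2/4}$, such that the transforms $\Psi_i(\zeta)=\int_0^\infty e^{\zeta x}\psi_i\,dx$ satisfy $[\zeta^{2i'-1}]\Psi_i=\delta_{ii'}$ for $1\le i,i'\le n$. This amounts to inverting a Gram matrix.

For $\Re\zeta\le0$, integration by parts gives $\Psi_i^{(k)}(\zeta)=O((1+|\zeta|)^{-k-2})$. Moreover $\Psi_i(\zeta)-\Psi_i(-\zeta)$ is a polynomial times $e^{\zeta^2}$. So the same bound holds for $|\arg\zeta|\ge\vartheta'$, where we fix $\vartheta'\in(\pi/4,\vartheta)$. For $c=(c_{l,i})\in(\C^L)^n$ with $|c|=1$, and $T$ large, let
$$u_0(x)=T^{-n}\sum_{l,i}\frac{c_{l,i}}{\sqrt{D_l}}\,\psi_i\Big(\frac x{\sqrt{D_lT}}\Big)e^{-\nu_lx}\,\mathbf 1_{x>0}.$$
Rotating the path of integration gives $F(0,\nu)=T^{1/2-n}\sum c_{l,i}\Psi_i(\sqrt{D_lT}(\nu-\nu_l))$. If $r_0$ was chosen small enough, all the arguments of the $\Psi_i$ satisfy $|\arg\zeta|\ge\vartheta'$ when $z\in\Sigma$. Therefore
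$$\|u_0\|_{(2n-1)}\le C,\qquad\|e^{\es x}u_0\|_2^2\le CT^{\frac12-2n},\qquad[z^{2i-1}]f(0,z)=T^{i-n}(c_{l,i}+o(1)).$$
These estimates persist if $u_0$ is cut off far enough to the right, independently of $c$. We do so.

By (ii), we can choose $c$ so that $u_0$ has order at least $n$. In \eqref{coef}, use \eqref{m2} for $s\le T$ and Lemma \ref{l-unif} for $s\ge T$. For $i\le n$ and $\ep$ small,
$$\int_0^\infty(1+s)^{i-1}m^{1-\ep}ds\le CT^{i-(n+\frac14)(1-\ep)}+CT^{i-(n+\frac1{10})(1-\ep)}=o(T^{i-n}).$$
So $T^{n-i}a_{l,2i-1}=c_{l,i}+o(1)$. The left side vanishes for $i<n$, and $|c|=1$. Hence $a_{2n-1}\ne0$ for large $T$, and the order is $n$.

If $P$ and $b$ are real, conjugation permutes the $\nu_l$. Let $V$ be the real subspace of $\C^L$ in which conjugate $\nu_l$ carry conjugate entries. The datum is real for $c\in V^n$, and the moments of real data lie in $V$. So the same argument applies with $V$ in place of $\C^L$.\qed

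\section{The Ginzburg-Landau equation in several dimensions}\label{s7}
We now prove Theorem \ref{t4}. To show that the delay is at most logarithmic, we use Poon's frequency function \cite{Po}. We centre it slightly ahead of the front, a device borrowed from boundary unique continuation \cite{KN}. The notation of this section is independent of the preceding ones.

\subsection{The frequency}
We start the solution at time $t=1$; this only multiplies $\pi_e$ by a constant. Let
$$\omega=\frac{|x|^2}{4t}-t,\qquad g=t^{-N/2}e^{-\omega},\qquad W=u/g.$$
The function $g$ solves the linearised equation. By Kato's inequality, $|u|\le C\min(1,g)$. In the variables $\sigma=-1/t$ and $\zeta=x/t$,
\begin{equation}\label{appell}
W_\sigma=\Delta_\zeta W-t^2|u|^2W.
\end{equation}
For $y\in\R^N$, set $\tau=\ln t$, $x=ty+\sqrt t\,z$ and $\psi(\tau,z)=W$. Then
$$\psi_\tau=\Delta\psi-\tfrac12z\cdot\nabla\psi-A|\psi|^2\psi,\qquad A=tg^2,\qquad A_\tau/A=1-N+2t-\tfrac12x\cdot y.$$
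For $t\ge2$ we have $|\psi|\le C$, $|\nabla\psi|\le C\sqrt t$ and $A|\psi|^4\le Ct^{N+1}e^{-2|\omega|}$. Integrals and norms below are taken for the measure $e^{-|z|^2/4}dz$. Let
$$\cH_y=\int|\psi|^2,\qquad\cD=\int|\nabla\psi|^2,\qquad\cQ=\int A|\psi|^4,\qquad\cN_y=\frac{\cD+\cQ/2}{\cH_y}.$$
By backward uniqueness $\cH_y>0$. Let $h_y=\ln(C_0/\cH_y)$, with $C_0$ so large that $h_y\ge1$. We write these quantities as functions of $t$, and primes denote derivatives in $\tau$. We have
$$\cH_y'=2\int\psi\cdot\psi_\tau=-2(\cD+\cQ),\qquad(\cD+\cQ/2)'=-2\int|\psi_\tau|^2+\frac12\int A_\tau|\psi|^4.$$
The Cauchy-Schwarz inequality gives $\cN_y'\le\int A_\tau|\psi|^4/(2\cH_y)$. With $\Lambda_y=|y|^2/4-1$, we have $|z|^2/4=\omega+(2t-\frac12x\cdot y)+\Lambda_yt$. Since $se^{-s}\le1$, we obtain
\begin{equation}\label{freq}
2\cN_y\le h_y'\le4\cN_y,\qquad\cN_y'\le Ct^{2N+1}e^{h_y-\Lambda_yt}.
\end{equation}
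\begin{lemma}\label{l-freq}
There is $K$ such that, if $t_0\ge10$ and $\Lambda_yt_0\ge K(h_y(t_0)+\ln t_0)$, then
$$\cN_y(t)\le\min\big(h_y(t_0),\ \cN_y(t_0)+1/t_0\big)\qquad\text{for }t\ge t_0.$$
Moreover, for all $y,y'$ and $t\ge2$,
\begin{equation}\label{centre}
h_{y'}(t)\le h_y(7t)+t|y-y'|^2+C.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{freq}, there is $t_1\in[t_0/e,t_0]$ with $\cN_y(t_1)\le h_y(t_0)/2$. From $t_1$ on, as long as $\cN_y\le h_y(t_0)$, we have $h_y(t)\le4h_y(t_0)t/t_0$. Then \eqref{freq} gives $\cN_y'\le1/t$ if $K$ is large. The total increase of $\cN_y$ is thus at most $1/t_1<1/2$. So the bound persists, and the first claim follows.

By \eqref{appell}, $|W|$ is a subsolution of the heat equation. Its representation from time $t$ and the Cauchy-Schwarz inequality give, at time $7t$,
\begin{equation}\label{pt}
|W|^2\le C\,\cH_{y'}(t)\,e^{7t|\zeta-y'|^2/16}.
\end{equation}
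Inserting this into $\cH_y(7t)$ gives \eqref{centre}.
\end{proof}

\subsection{The frequency is bounded at the critical speed}
\begin{proposition}
The function $\cN_{2e}$ is bounded on $[2,+\infty)$.
\end{proposition}
\begin{proof}
{\bf Step 1.} Call a point $y$ of the half-space $\{y\cdot e>2\}$ regular if $\liminf h_y(t)/t<\Lambda_y/K$. At such a point $h_y=O(\ln t)$, by Lemma \ref{l-freq}. By \eqref{centre}, the regular points form an open and closed subset of the half-space.

Suppose that this subset is empty. By \eqref{pt}, $W$ vanishes at $\sigma=0$ on $\{\zeta\cdot e>3\}$, where the potential in \eqref{appell} is bounded. We use the theorem of Escauriaza, Seregin and \v Sver\'ak \cite[Theorem 5.1]{ESS}: a bounded solution of $|W_\sigma-\Delta W|\le C|W|$ in a half-space that vanishes at the final time vanishes identically, with no boundary condition required. So $u(3,\cdot)$ vanishes on a half-space, and then everywhere by analyticity \cite{Ta}. This is impossible.

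Hence every point is regular. Letting $y\to2e$ in \eqref{centre}, we find $M(t):=h_{2e}(t)+\ln t=o(t)$.

\medskip\noindent{\bf Step 2.} For large $t$, let $y=(2+\delta)e$ with $\delta=4KM(7t)/t$. Then $\Lambda_y\ge\delta$ and $t\delta^2=o(M(7t))$. By \eqref{centre}, $h_y(t)\le2M(7t)$, so Lemma \ref{l-freq} applies from time $t$. For a fixed $\varrho\ge2$ and large $t$, \eqref{centre} and \eqref{freq} then give
$$M(7\varrho t)\le h_y(49\varrho t)+7\varrho t\delta^2+\ln(7\varrho t)+C\le C(\ln\varrho)\,M(7t),$$
with $C$ independent of $\varrho$. As $M$ is increasing and $\varrho$ is arbitrary, $M(t)=O(t^\ep)$ for every $\ep>0$.

\medskip\noindent{\bf Step 3.} For large $t_0$, let $y=(2+t_0^{-9/10})e$. By Step 2 and \eqref{centre}, Lemma \ref{l-freq} applies from time $t_0$. Let $t\in[t_0,2t_0]$. The Gaussian weights centred at $y$ and at $2e$ have ratio $1+O(t^{-3/10})$ for $|z|\le t^{1/10}$. The region $|z|\ge t^{1/10}$ contributes $O(\exp(-t^{1/5}/5))$ to $\cH$, $\cD$ and $\cQ$, which is negligible by Step 2. Hence
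$$1+\cN_{2e}(t)\le(1+Ct_0^{-3/10})(1+\cN_{2e}(t_0))\qquad(t_0\le t\le2t_0).$$
We conclude by iterating over dyadic times.
\end{proof}

\subsection{Convergence ahead of the front}
Take $e=e_1$, $y=2e_1$ and $\cH=\cH_y$. We now know that $\cD\le C\cH$ and $\cH\ge ct^{-C}$. Here $\omega=\sqrt t\,z_1+|z|^2/4$. Let $\ell=t^{-2/5}$. Both $\sup_{z_1\ge\ell}A$ and $\int_{z_1\le-\ell}|\psi|^2$ decay faster than every power of $t$. Poincar\'e's inequality in the slab $|z_1|\le2\ell$ therefore gives the approximate Dirichlet condition
\begin{equation}\label{dir}
\int_{z_1\le2\ell}|\psi|^2\le C\ell^2\cH.
\end{equation}
Let $\chi=\chi_0(z_1/\ell)$, where $\chi_0$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. Let $(P_\alpha)$ be the Hermite polynomials that are odd in $z_1$, orthonormal on $\{z_1>0\}$. They form a basis of Dirichlet eigenfunctions of $\Delta-\frac12z\cdot\nabla$, with eigenvalues $-|\alpha|/2$. The factor of $P_\alpha$ depending on $z_1$ vanishes at $0$, and its derivative is $O(|\alpha|)$ on $[0,1]$.

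Set $c_\alpha=\int\chi\psi P_\alpha$. When we test the equation against $\chi P_\alpha$, the terms containing derivatives of $\chi$ are supported in the slab and have norm $O(|\alpha|\ell^{-1/2})$. So \eqref{dir} gives
$$\Big|c_\alpha'+\frac{|\alpha|}2c_\alpha\Big|\le C|\alpha|t^{-1/5}\cH^{1/2},\qquad\sum|c_\alpha|^2=(1+o(1))\cH,\qquad\sum|\alpha||c_\alpha|^2\le C\cH.$$
For a large fixed $J$, the vector $(c_\alpha)_{|\alpha|\le J}$ thus has size $\cH^{1/2}$. It solves a constant diagonal system with an integrable linear perturbation. By Levinson's theorem \cite[Theorem 1.3.1]{Ea}, a nonzero solution of such a system has the size of one of the unperturbed exponentials. Hence $\cH\asymp t^{-k-1}$ for some integer $k\ge0$.

We now integrate each equation, from $+\infty$ if $|\alpha|\le k+1$ and forwards otherwise. We find that $t^{(k+1)/2}c_\alpha$ is within $C|\alpha|t^{-1/5}$ of a constant, which is zero unless $|\alpha|=k+1$. So there is a polynomial $\mathcal P$, a combination of the $P_\alpha$ with $|\alpha|=k+1$, such that
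\begin{equation}\label{conv}
\int\big|t^{\frac{k+1}2}\psi-\mathcal P\,\mathbf 1_{z_1>0}\big|^2\le C\inf_{J>k+1}\big(J^{N+2}t^{-2/5}+J^{-1}\big)\le Ct^{-2\ep}
\end{equation}
for some small $\ep>0$. Since $\cH\asymp t^{-k-1}$, we have $\mathcal P\ne0$. Let $\pi_e(z')=\partial_1\mathcal P(0,z')$. It has degree at most $k$. It is not zero, because the odd Hermite polynomials of one variable have a simple zero at $0$, and $\alpha_1$ is determined by the other components of $\alpha$.

\subsection{Convergence at the front}
Let $\xi=x-2te_1$ and $v=e^{\xi_1}u=t^{-N/2}e^{-|z|^2/4}\psi$. Then $v_t=\Delta v-e^{-2\xi_1}|v|^2v$. Fix a large $t_0$ and $|z'|\le R$, and set
$$b_0=t_0^{-\frac{N+2+k}2},\qquad p=b_0\,\pi_e(z')e^{-|z'|^2/4},\qquad v^0=e^{\xi_1}U_p(\xi_1).$$
The function $v^0$ is a stationary solution, and $|v^0-p(\xi_1)_+|\le Cb_0\ln t_0$. Let $\ep'=2\ep/(N+4)$, $\rho=t_0^{1/2-\ep'}$ and $K'=N+2+k$. Consider the cylinder
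$$-K'\ln t_0<\xi_1<\rho,\qquad|\xi'-\sqrt{t_0}\,z'|<\rho,\qquad t_0-\rho^2<t\le t_0.$$
By \eqref{conv} and Taylor's formula for $\mathcal Pe^{-|z|^2/4}$, the root mean square of $v-v^0$ on this cylinder is at most $Cb_0\rho\,t_0^{-\ep'}$.

The map $v\mapsto|v|^2v$ is monotone, so $w=(|v-v^0|-Ct_0^{-K'})_+$ is a subsolution of the heat equation. It vanishes on the face $\xi_1=-K'\ln t_0$, since $u$ is bounded. The local maximum principle and the Lipschitz estimate at a flat boundary give
$$w(t_0,\xi_1,\sqrt{t_0}\,z')\le Cb_0t_0^{-\ep'}(\xi_1+K'\ln t_0)\qquad(-K'\ln t_0\le\xi_1\le\rho/2).$$
We multiply by $e^{-\xi_1}$ and take $\xi_1=\ln b_0+x_1$ with $x_1\ge-R$. This shows that $u-U_{p/b_0}(x_1)\to0$ uniformly. For $\xi_1\ge\rho/2$, both terms tend to $0$. Theorem \ref{t4} is proved.\qed

\appendix
\section{Proof of Proposition \ref{p-slope}}\label{app}
We write both envelopes as $\es(X(s)-Y)\le\varphi(s)$, and we introduce two parameters $\delta$ and $s_0$.
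\begin{itemize}
\item In case (P), let $\varphi=\min(\es|Y|,\beta_+\ln\frac ts)$ for $s\le t$ and $\varphi=-\beta_-\ln\frac st$ for $s\ge t$. The bound also holds for $s<1$, since $\es|Y|\le\beta_+\ln t$. Let $\delta=2(n+2)\frac{\ln t}t$ and $s_0=(n+1)^3\ln^2t$.
\item In case (S), let $\varphi=\frac\beta\gamma(1-(s/t)^\gamma)$, $\delta=\frac\beta{\gamma t}$ and $s_0=e^{-4/\gamma}t$. The bound at $s=0$ gives $\es|Y|\le\beta/\gamma+C$.
\end{itemize}
In both cases $|\varphi(s)|\le\delta|t-s|$, $\varphi\le0$ for $s\ge t$, and $n/t\le\delta=o(t^{-1/2})$. So we have a frame. Set $a_{-1}=0$. We shall prove that
\begin{equation}\label{goal}
S_r=\frac{a_{l,2n-1}}\pi\,e^{i\omega_lt-\nu_lY}\int_0^{r^2}e^{-\sigma t}(-\sigma)^{n-1}\sqrt\sigma\,d\sigma+O(r)+o(1),
\end{equation}
where $O(r)$ is uniform along the sequence. By Proposition \ref{p-frame}, this gives (ii). In the situation of (i), it shows that every limiting front has slope $0$. Such a front vanishes by Proposition \ref{p-front}, and (i) follows.

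\subsection*{The odd reflection}
Define $h_s$ by
$$g(s,z)e^{-\nu(z)Y}-g(s,-z)e^{-\nu(-z)Y}=2z\,h_s(-z^2).$$
Define $h_{\rm in}$ in the same way from $f(0,z)$, and let $H_s(\sigma)=e^{\sigma s}h_s(\sigma)$. Duhamel's formula gives
$$S_r=\frac{e^{i\omega_lt}}\pi\int_0^{r^2}e^{-\sigma t}\Big(h_{\rm in}(\sigma)-\int_0^tH_s(\sigma)\,ds\Big)\sqrt\sigma\,d\sigma.$$
By \eqref{Gb}, $|g(s,z)e^{-\nu(z)Y}|\le Ce^{\varphi+C_1|z||\varphi|}$, where $\varphi=\varphi(s)$. Cauchy's estimate on discs of radius $r_0/(1+|\varphi|)$ yields
\begin{equation}\label{hs}
|h_s(\sigma)|\le C(1+|\varphi|)\,e^{\varphi+C_1\sqrt{|\sigma|}\,|\varphi|}\qquad(\sigma\in\C,\ |\sigma|\le r_0^2).
\end{equation}
Let $T_n$ denote the Taylor polynomial of degree less than $n$ at $\sigma=0$, with $T_0=0$. By Lemma \ref{l-mom},
$$T_nh_{\rm in}-\int_0^\infty T_nH_s\,ds=a_{l,2n-1}e^{-\nu_lY}(-\sigma)^{n-1}.$$
So the error in \eqref{goal} is bounded by the integral, against $e^{-\sigma t}\sqrt\sigma\,d\sigma$ on $(0,r^2)$, of
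\begin{equation}\label{err}
|h_{\rm in}-T_nh_{\rm in}|+\int_0^t|H_s-T_nH_s|\,ds+\int_t^\infty|T_nH_s|\,ds.
\end{equation}
If $n$ is fixed and $\|u_0\|_{(2n+1)}$ is bounded, we are in case (P). Taylor's formula on the imaginary $z$-axis bounds the first term by $C\sigma^n(\ln t)^{2n+1}t^{\beta_+}e^{C\sqrt\sigma\ln t}$. Its contribution is $O((\ln t)^{2n+1}t^{-2/5})$. If instead $u$ is fixed, $h_{\rm in}$ satisfies \eqref{hs} with $s=0$. We then treat it as a unit mass at $s=0$ in the second term.

\subsection*{The Taylor remainders}
Let $\bar s=\max(s,s_0)$ and $\rho=n/\bar s$. Then $\rho\le r_0^2$ for large $t$. Set
$$W(s)=(\bar s/t)^n\exp\big(\varphi+2C_1|\varphi|\sqrt{\delta+\rho}\big),\qquad K_s=H_s\mathbf 1_{\sigma<\rho}-T_nH_s.$$
Thus $H_s-T_nH_s=K_s+H_s\mathbf 1_{\sigma>\rho}$ and $T_nH_s=H_s\mathbf 1_{\sigma<\rho}-K_s$. We estimate the three pieces in turn.

\medskip\noindent{\bf The term $K_s$.} It vanishes for $n=0$. For $n\ge1$, the residue theorem gives
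$$K_s(\sigma)=\frac1{2\pi i}\int_{|w|=\rho}\Big(\frac\sigma w\Big)^n\frac{H_s(w)}{w-\sigma}\,dw.$$
Put $w=\rho e^{i\theta}$ with $|\theta|\le\pi$, $\sigma=n\xi/t$ and $\varpi=\bar s/t$. Then $|e^{ws}|\le e^{n-cn\theta^2}$. Also
$$|e^{i\theta}-\varpi\xi|\ge\max\big(|1-\varpi\xi|,(1+\varpi\xi)|\sin\tfrac\theta2|\big)\ge c|\theta|^{1/2}|1-\varpi^2\xi^2|^{1/2}.$$
The integral in $\theta$ gives a factor $Cn^{-1/4}$, so that
$$\int_0^\infty e^{-\sigma t}|K_s|\sqrt\sigma\,d\sigma\le C(1+|\varphi|)W\,\frac{n^{5/4}}{t^{3/2}}\int_0^\infty\frac{(\xi e^{1-\xi})^n\sqrt\xi}{|1-\varpi^2\xi^2|^{1/2}}\,d\xi.$$
We have $|1-\varpi^2\xi^2|\ge\xi\max(\varpi^2|\xi-1/\varpi|,\ |1/\xi-\varpi|)$. The measure $(\xi e^{1-\xi})^nd\xi$ has mass $O(n^{-1/2})$, and a bounded density in each of the variables $\xi$ and $1/\xi$. So the last integral is at most $Cn^{-1/4}\min(1,1/\varpi)$. Hence $K_s$ contributes at most
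$$Cnt^{-3/2}(1+|\varphi|)\min(1,t/s)\,W(s).$$

\noindent{\bf The term $H_s\mathbf 1_{\sigma>\rho}$, for $s\le t$.} If $\sigma\ge4\delta$, then \eqref{hs} gives $|h_s|\le Ce^{\sigma(t-s)/2}$. After integration in $s$ and $\sigma$, this range contributes $O(r)$. For $\rho<\sigma<4\delta$ we use
$$e^{-\rho(t-s)}\le(\bar s/t)^n,\qquad(1+|\varphi|)\int_0^{4\delta}e^{-\sigma'(t-s)}d\sigma'\le C\delta.$$
This range contributes at most $C\delta^{3/2}W(s)$.

\medskip\noindent{\bf The term $H_s\mathbf 1_{\sigma<\rho}$, for $s\ge t$.} Here
$$\int_0^\rho e^{\sigma(s-t)}\sqrt\sigma\,d\sigma\le\sqrt\rho\,e^{n(1-t/s)}\min\Big(\rho,\frac1{s-t}\Big).$$
For $s\le2t$ we have $e^{n(1-t/s)}\le(s/t)^n$ and $\rho\le\delta$, so the contribution is at most $C\delta^{3/2}W$. For $s\ge2t$ we have $e^{n(1-t/s)}\le e^{-cn}(s/t)^n$, so it obeys the bound found for $K_s$.

\medskip
It remains to show that
$$I=\int_0^\infty\big(\delta^{3/2}+nt^{-3/2}(1+|\varphi|)\big)\min(1,t/s)\,W(s)\,ds\longrightarrow0.$$
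The integral includes the unit mass at $s=0$, and it stops at $t$ when $n=0$.

\subsection*{Case (P)}
For $s\le t$, the quantity $|\varphi|\sqrt{\delta+\rho}$ is bounded. Since $(\ln t)^{2n}\le(20n)^{2n}t^{1/10}$, we get, for $s\le s_0$,
$$W\le C(s_0/t)^ne^{-\es Y}\le C(n+1)^{-7n}(\ln t)^{2n}t^{11/10}\le Ct^{6/5}.$$
For $s_0\le s\le t$ we have $W\le C(t/s)^{11/10}$. For $s\ge t$ and $n\ge1$ we have $W\le(t/s)^{c/2}$, because $\beta_-\sqrt\delta\to0$. Hence
$$I\le C(n+1)^5(\ln t)^4t^{-3/10}\le C(\ln t)^4t^{-1/20}\to0.$$

\subsection*{Case (S)}
For $s\le s_0$ we have $W\le Ce^{-2\beta/\gamma}$, so this range contributes $O(t^{-1/2})$. For $s\ge s_0$, set $\tau=\ln(s/t)$ and $\chi=(e^{\gamma\tau}-1-\gamma\tau)/\gamma\ge c\tau^2$. Then
$$n\tau+\varphi\le C-\beta\chi,\qquad|\varphi|\le C\beta(\chi+\sqrt\chi).$$
Since $\delta+\rho\le C\beta/t$ and $\beta=o(\sqrt t)$, we have $|\varphi|\sqrt{\delta+\rho}=o(1)(\beta\chi+\sqrt{\beta\chi})$. Therefore $W\le Ce^{-\beta\chi/2}$ and $(1+|\varphi|)W\le C\sqrt\beta\,e^{-\beta\chi/2}$. We conclude that
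$$I\le Ct^{-1/2}+C\frac{\beta^{3/2}}{\sqrt t}\int_\R e^{-c\beta\tau^2}d\tau\le\frac{C\beta}{\sqrt t}\to0.$$
This proves \eqref{goal}.\qed

\end{document}
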